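\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vr}{v_{\mathrm{rms}}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Ballistic annihilation with power-law velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Particles start from a Poisson process on the line, move at independent constant velocities, and annihilate in pairs. For the velocity density proportional to $|v|^{k-1}$, Ben-Naim, Redner and Leyvraz predicted that the particle density and the root mean square velocity decay like $t^{-\alpha}$ and $t^{-\beta}$, where $\alpha+\beta=1$ and $\alpha$ varies with $k$. For all sufficiently small $k$, we show that the product of time, density and root mean square velocity stays between two positive constants, and that the density lies between two powers of $t$ whose exponents are both $-2k(1+o(1))$. We also find the exact critical speed of the corresponding bullet process. It can be any point of the support of the speed law, including either endpoint.
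\end{abstract}

\maketitle

\section{Introduction}

Ballistic annihilation is easy to define, but little has been proved about it when velocities are continuous. Particles start from the points of a unit intensity Poisson process on $\R$ and travel at independent constant velocities with law $\mu$. When two of them meet, both disappear. Let $\rho(t)$ be the expected number of particles per unit length at time $t$, and let $\vr(t)$ be the root mean square velocity of these particles. In 1993, Ben-Naim, Redner and Leyvraz \cite{BRL} predicted that
\[
\rho(t)\approx t^{-\alpha},\qquad \vr(t)\approx t^{-\beta},\qquad \alpha+\beta=1.
\]
They also predicted that the exponents are not universal: if $\mu$ has density proportional to $|v|^{k-1}$, then they should change with $k$. Our main result establishes the scaling relation and the nonuniversality for an interval of values of $k$. Throughout, $c$, $C$ and $k_0$ denote positive absolute constants, and subscripts on $C$ indicate further dependence.

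\begin{thm}\label{thm:main}
Let $0<k\le k_0$ and let $\mu(dv)=\frac k2|v|^{k-1}dv$ on $[-1,1]$. The following hold for all $t\ge1$.
\begin{enumerate}[(i)]
\item The scaling relation is satisfied up to constants:
\[
c\sqrt k\le t\,\rho(t)\,\vr(t)\le C\sqrt k.
\]
\item The density decays at a polynomial rate that depends on $k$:
\[
c\,t^{-2k-Ck^2\log(1/k)}\le\rho(t)\le C\,t^{-2k+4k^2}.
\]
\end{enumerate}
\end{thm}

Part (i) does not presuppose the exponents. It shows that if either one exists then so does the other, and $\alpha+\beta=1$. Part (ii) shows that infinitely many different powers occur. This falls short of the full prediction in two ways. We do not prove that $\log\rho(t)/\log t$ converges, and our $k_0$ is small, so the uniform law $k=1$ is not covered.

Neither symmetry nor an exact power law is needed. Put $m(r)=\mu([-r,r])$. Call $\mu$ \emph{$k$-singular} if it is atomless, supported in $[-1,1]$, and
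\begin{equation}\label{eq:sing}
m(r')\le(r'/r)^k\,m(r)\qquad\text{for all }0<r\le r'.
\end{equation}
For every such law we determine the velocity profile up to constants. The typical speed is the one at which a particle covers one interparticle distance by time $t$.

\begin{thm}\label{thm:general}
Let $\mu$ be $k$-singular with $k\le k_0$, and let $\delta=Ck\log(1/k)$. Fix $t>0$ and put $\sigma=1/(t\rho(t))$.
\begin{enumerate}[(i)]
\item The density satisfies $c\,m(\sigma)^{2+\delta}\le\rho(t)\le C\,m(\sigma)^2$.
\item The velocity law of the particles alive at time $t$ has a density $f_t$ with respect to $\mu$, and for every $n\ge1$,
\[
c\,\mathbf 1_{\{|v|\le c\sigma\}}\le m(\sigma)f_t(v)\le C_n(1+|v|/\sigma)^{-n}.
\]
\end{enumerate}
\end{thm}

\subsection{Applications to the bullet process}

Start the particles on $(0,\infty)$ only, and add one at the origin with velocity $v$. Let $\theta(v)$ be the probability that the added particle is never hit. For symmetric $\mu$, Sidoravicius and Tournier \cite{ST} proved that $\theta(v)=0$ when $v>0$, and conjectured that $\theta(v)>0$ when $v<0$. We confirm this for $k$-singular laws with small $k$, and estimate $\theta$ near the transition.

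\begin{thm}\label{thm:theta}
Let $\mu$ and $\delta$ be as in Theorem \ref{thm:general}.
\begin{enumerate}[(i)]
\item If $v<0$ then $\theta(v)>0$, and if $v>0$ then $\theta(v)=0$.
\item If $\mu$ is symmetric, then $c\,m(|v|)^{(1+\delta)/2}\le\theta(v)\le C\,m(|v|)^{1/2}$ for $v<0$.
\end{enumerate}
\end{thm}

Exchanging space and time turns this half-line model into the \emph{bullet process}. There, bullets with independent speeds leave the origin at the times of a Poisson process and annihilate when they collide. The question is how fast the first bullet must be to have a chance of surviving.

\begin{cor}\label{cor:bullet}
Fix $w_0\in[1,2]$ and $0<k\le k_0/16$. Fire bullets with independent exponential delays and with speed density proportional to $|w-w_0|^{k-1}$ on $[1,2]$. A first bullet faster than $w_0$ survives with positive probability, and one slower than $w_0$ almost surely perishes. If $w_0=2$, then almost surely no bullet survives.
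\end{cor}

Dygert, Kinzel, Junge, Raymond, Slivken and Zhu \cite{DKJ} showed that, for the uniform law on three or more speeds, the second fastest bullet can survive and the slowest cannot. The cases $w_0=2$ and $w_0=1$ show that either half of this transition can be absent for a speed law with a density.

\subsection{History}

Elskens and Frisch \cite{EF} solved the model with two velocities. Piasecki \cite{Pia} observed that a surviving trajectory separates the particles on its two sides, and derived closed equations for an arbitrary velocity law. These were solved for three symmetric velocities in \cite{DRFP}. Rigorous results on three velocities began with \cite{DKJ,ST}, and Haslegrave, Sidoravicius and Tournier \cite{HST} proved that stationary particles survive exactly when their proportion exceeds $1/4$.

For continuous laws, the exponents have been studied by simulation \cite{BRL,RDP} and through the Boltzmann approximation \cite{BRL,KS,Tri}. The simulations in \cite{RDP} give $\alpha\approx0.785$ for the uniform law. Meisel \cite{Mei} characterized the critical speed of a general bullet process as an almost sure upper limit. We know of no published two-sided power bounds on $\rho$ for an atomless law, nor of such a law whose critical speed has been identified.

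We will use one result of Broutin and Marckert \cite[Theorem 1]{BM}, a case of which is credited to Nazarov in \cite{DKJ}. If $2n$ bullets have i.i.d.\ atomless speeds and i.i.d.\ positive delays, then
\begin{equation}\label{eq:BM}
\P[\text{all }2n\text{ bullets annihilate}]=\prod_{i=1}^n\Bigl(1-\frac1{2i}\Bigr)\le(2n+1)^{-1/2}.
\end{equation}

\subsection{Overview of proofs}

At time $t$ there is a cutoff speed $r$. Faster particles are mostly gone, while slower ones have hardly moved relative to the interparticle distance. This suggests $rt\approx1/\rho$, which is the mean free path heuristic of \cite{BRL}. When $k$ is small, few survivors have speed comparable to $r$. So, as $r$ decreases, nearly every particle that it passes destroys one much slower particle. This gives $d\log\rho\approx2\,d\log m(r)$, and hence $\alpha\approx2k$.

The difficulty is to keep the errors from accumulating over infinitely many scales. Section \ref{sec:renewal} provides exact identities for this purpose. As in \cite{Pia,DKJ,HST}, we use the independence created by an unobstructed line. We consider all such lines with a given velocity at once. Their starting points form a regenerative set, whose Laplace exponent has a factorization analogous to that of Wiener and Hopf. In Section \ref{sec:slow} we assume that the survival probability of a stationary particle has decayed slowly so far, and that slow particles have fared about equally well. We then recover both assumptions with better constants. Section \ref{sec:fast} shows that fast particles are rare and proves Theorems \ref{thm:main} and \ref{thm:general}. Section \ref{sec:bullet} treats the half-line.

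\section{Renewal along unobstructed lines}\label{sec:renewal}

In this section $\mu$ is any atomless law on $[-1,1]$. Up to any fixed time, the process splits into finite pieces that do not interact, and almost surely all collisions are binary.

For an interval $I$, the \emph{$I$-process} uses only the particles that start in $I$. Fix $t>0$ and let $\ell(y,v)=\{(y+vs,s):0\le s\le t\}$. A process \emph{avoids} this segment if none of its trajectories touches it. Considering the first time the segment is touched gives the following rule, which we call \emph{gluing}.
\begin{quote}
For $y\in I$, the $I$-process avoids $\ell(y,v)$ if and only if the processes on the two sides of $y$ both do. It is then their union up to time $t$. The same condition decides whether a particle added at $y$ with velocity $v$ is alive at time $t$.
\end{quote}

For $v\in\R$, let $a_v(t)$ and $b_v(t)$ be the probabilities that the $(0,\infty)$-process and the $(-\infty,0)$-process avoid $\ell(0,v)$. Reflecting $\mu$ turns each statement about $a$ into one about $b$, and we use these mirror statements freely. By gluing and the Mecke formula,
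\begin{equation}\label{eq:rho}
\rho(t)=\int a_v(t)b_v(t)\,\mu(dv),\qquad f_t(v)=\frac{a_v(t)b_v(t)}{\rho(t)}.
\end{equation}
We set $S(t)=a_0(t)b_0(t)$. The function $a_v(t)$ is non-increasing in $v$ and in $t$, and is at least $e^{-(|v|+1)t}$. It is also continuous. Indeed, the minimum of $x-vs$ over the points $(x,s)$ of the trajectories up to time $t$ is continuous in $(v,t)$. This minimum has no atoms, because the configuration seen from the first particle is independent of where that particle starts.

Let $G_t^{v,w}(x)$ be the probability that the $(0,x)$-process avoids both $\ell(0,v)$ and $\ell(x,w)$. Let $F_t^{v,w}(x)$ be the probability that, in addition, all its particles are dead by time $t$. The value $v=-\infty$ or $w=\infty$ means that the corresponding segment is omitted. Note that $G_t$ is non-increasing in $t$ and $F_t$ is non-decreasing. We abbreviate
\[
G_t^u=G_t^{u,u},\qquad F_t^u=F_t^{u,u},\qquad U_t^u(x)=\int_0^xG_t^u(y)\,dy,
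\]
and omit the superscript when $u=0$. Hats denote Laplace transforms in $x$. Put
\[
a_v(t,\lambda)=\lambda\hat G_t^{v,\infty}(\lambda),\qquad b_w(t,\lambda)=\lambda\hat G_t^{-\infty,w}(\lambda).
\]
These are the avoidance probabilities when the half-line is truncated at an independent exponential distance with rate $\lambda$. They extend continuously to $\lambda=0$, where they equal $a_v(t)$ and $b_w(t)$. Also $a_{-\infty}=1$.

For $v>u$, the lines from $0$ and $x$ with velocities $v$ and $u$ meet at time $T=x/(v-u)$. Let $\Delta^{v,u}(x)=G_T^{v,u}(x)$. This is the probability that the $(0,x)$-process annihilates inside the resulting triangle, so
\begin{equation}\label{eq:tri}
\Delta^{v,u}(x)\le F_s^{v',u'}(x)\qquad\text{if }v'\le v,\ u'\ge u\text{ and }s\ge T.
\end{equation}
Decomposing according to the first particle to touch $\ell(0,v)$ gives, for $\lambda\ge0$,
\begin{equation}\label{eq:first}
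1-a_v(t,\lambda)=\int_{u<v}\mu(du)\int_0^{(v-u)t}e^{-\lambda x}\,\Delta^{v,u}(x)\,a_u\Bigl(\frac x{v-u},\lambda\Bigr)dx.
\end{equation}

\subsection{A factorization}

Call $y$ a \emph{$u$-cut} of a process if the process avoids $\ell(y,u)$. The $u$-cuts form an open set. The first lemma says that a finite system always has one.

\begin{lemma}\label{lem:cut}
For each $u\in\R$ and $x>0$, the $(0,x)$-process almost surely has a $u$-cut in $(0,x)$.
\end{lemma}

\begin{proof}
Subtract $u$ from all velocities, so that cuts are vertical and no particle is stationary. Draw time upward, and suppose that some trajectory passes above every $y\in(0,x)$. The highest one moves left when $y$ is near $0$, and moves right when $y$ is near $x$. There are finitely many trajectories. So there is a point $y$ such that the highest trajectory just to its left is a left-mover $A$, and the highest just to its right is a right-mover $B$.

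Let $h_A$ and $h_B$ be their heights above $y$. If $h_A>h_B$, then $A$ started to the right of $y$ and lies above $B$ just to the right of $y$, a contradiction. Likewise $h_B>h_A$ is impossible. If $h_A=h_B$, then $A$ and $B$ meet and both continue, which is also impossible.
\end{proof}

Splitting a configuration at its first cut leads to the factorization.

\begin{lemma}\label{lem:factor}
Let $u\in\R$ and $-\infty\le v\le u$. There is a nonnegative random variable $Y=Y_t^{v,u}$ such that
\begin{equation}\label{eq:ratio}
\frac{a_v(t,\lambda)}{a_u(t,\lambda)}=\frac{a_v(t)}{a_u(t)}\,\E e^{-\lambda Y}.
\end{equation}
As measures on $[0,\infty)$, we have $F_t^{v,u}\le\frac{a_v(t)}{a_u(t)}\,\P[Y\in\cdot\,]*F_t^u$. Moreover,
\begin{equation}\label{eq:WH}
\lambda\hat G_t^u(\lambda)=a_u(t,\lambda)\,b_u(t,\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Fix $w\in[u,\infty]$. Let $\mathcal E^{v,w}(x)$ be the event that defines $G_t^{v,w}(x)$, and let $Z(x)$ be the Lebesgue measure of the set of $u$-cuts of the $(0,x)$-process in $(0,x)$. If $y$ is such a cut, then the cuts in $(0,y)$ are those of the $(0,y)$-process. So, for $\kappa>0$, the integral of $\kappa e^{-\kappa Z(y)}$ over the cuts $y$ equals $1-e^{-\kappa Z(x)}$. Since $v\le u\le w$, gluing at $y$ gives
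\[
\E\bigl[1-e^{-\kappa Z(x)};\mathcal E^{v,w}(x)\bigr]=(\nu_\kappa*G_t^{u,w})(x),\qquad\nu_\kappa(y)=\kappa\,\E\bigl[e^{-\kappa Z(y)};\mathcal E^{v,u}(y)\bigr].
\]
By Lemma \ref{lem:cut}, the left side increases to $G_t^{v,w}(x)$ as $\kappa\to\infty$. The continuity theorem for Laplace transforms \cite[Section XIII.1]{Fel} now shows that $\nu_\kappa(y)\,dy$ converges vaguely on $[0,\infty)$ to a measure $\nu$ with
\[
\hat\nu=\hat G_t^{v,w}/\hat G_t^{u,w}.
\]
The measure $\nu$ does not depend on $w$. Taking $w=\infty$ gives \eqref{eq:ratio}, with $Y$ distributed as $\nu$ normalized. Taking $v=-\infty$ and comparing $w=\infty$ with $w=u$ gives \eqref{eq:WH}.

Finally, take $w=u$ and add the requirement that all particles are dead by time $t$. If we retain this requirement only to the right of $y$, the same computation gives the upper bound $\nu_\kappa*F_t^u$. Letting $\kappa\to\infty$ proves the inequality.
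\end{proof}

In particular, $a_v(t,\lambda)/a_u(t,\lambda)$ is non-increasing in $\lambda$ when $v\le u$, and $a_u(t,\lambda)$ is non-decreasing in $\lambda$. Write $\xi_t=Y_t^{-\infty,0}$, and let $\xi_t^*$ be its mirror analogue, independent of $\xi_t$. Multiplying Laplace transforms shows that
\begin{equation}\label{eq:dom}
Y_t^{v,0}\text{ is stochastically dominated by }\xi_t\text{ for every }v\le0.
\end{equation}

\subsection{The blocks between cuts}

Fix $u$, and let $\P^\circ$ be the law of the $(0,\infty)$-process conditioned to avoid $\ell(0,u)$. Let $\mathcal Z\subseteq(0,\infty)$ be its set of $u$-cuts. We call the components of $(0,\infty)\setminus\mathcal Z$ \emph{blocks}. Any interval of length $3(1+|u|)t$ without starting points contains an interval of cuts. Thus $\mathcal Z$ has infinite measure and block lengths have exponential tails. Index each block by the measure $z$ of the cuts to its left, and mark it with the particles it contains, seen from its left endpoint.

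\begin{lemma}\label{lem:regen}
Under $\P^\circ$, the marked blocks form a Poisson process with intensity $dz\otimes M$ for a finite measure $M$. The right-continuous inverse of $y\mapsto|\mathcal Z\cap(0,y)|$ is a subordinator with drift one and potential density $G_t^u$. In particular,
\begin{equation}\label{eq:subadd}
\int_y^{y+x}G_t^u\le U_t^u(x)\qquad\text{for all }x,y\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Gluing gives $\P^\circ[y\in\mathcal Z]=G_t^u(y)$. It also shows that, given $y\in\mathcal Z$, the configuration to the right of $y$ has law $\P^\circ$ after translation. This configuration is independent of the one in $(0,y)$, which determines $\mathcal Z\cap(0,y)$. Integrate over $y\in\mathcal Z$ and change variables to $z=|\mathcal Z\cap(0,y)|$. We find that, for almost every $z$, the blocks with index greater than $z$ are independent of the earlier ones and form a shifted copy of the whole process. Right-continuity extends this to every $z$. A simple, locally finite marked point process with this property is Poisson. The bound \eqref{eq:subadd} follows from the strong Markov property at the first passage above $y$.
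\end{proof}

From now on, blocks refer to $u=0$, and $x$ in an integral against $M$ denotes block length. A block is \emph{live} if one of its particles is alive at time $t$. Let $D_t$ be the right endpoint of the first live block under $\P^\circ$, and let $H(t)=\int_0^\infty F_t(x)\,dx$. We omit the argument $t$ when it is clear.

\begin{lemma}\label{lem:live}
The following hold.
\begin{enumerate}[(i)]
\item $M(\mathrm{live})=1/H$ and $\E D=H/S$. The left endpoint of the first live block has density $F_t/H$.
\item For $v>0$, we have $a_v(t)\le a_0(t)\,\P[D>vt]$.
\item The variables $\xi$ and $\xi^*$ have all moments, and for $q>0$,
\[
\E D^{q+1}\le C_q\frac HS\Bigl((H/S)^q+\E(\xi+\xi^*)^q\Bigr).
\]
\item $S(t)^2\le32\rho(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Laplace exponent of the subordinator is $1/\hat G_t(\lambda)=\lambda+\int(1-e^{-\lambda x})\,dM$. By \eqref{eq:ratio} and \eqref{eq:WH},
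\[
1+\int_0^\infty e^{-\lambda y}M(x>y)\,dy=\frac1S\,\E e^{-\lambda(\xi+\xi^*)}.
\]
Therefore
\begin{equation}\label{eq:mom}
1+\int x\,dM=\frac1S,\qquad\int x^{q+1}dM=\frac{q+1}S\,\E(\xi+\xi^*)^q.
\end{equation}
Let $\zeta$ be the index of the first live block. It is exponential with rate $M(\mathrm{live})$. By gluing, $F_t(y)$ is the $\P^\circ$-probability that $y$ is a cut with no live block before it. Integrating gives $H=\E\zeta$. The same description identifies the density in (i), and Wald's identity gives $\E D=H/S$.

If $D\le vt$, then some particle starts to the right of $0$ and is at or to the left of $vt$ at time $t$. It must touch $\ell(0,v)$, which proves (ii).

The variable $D$ is the sum of $\zeta$, the lengths of the blocks before index $\zeta$, and the length of one live block. Rosenthal's inequality, applied conditionally on $\zeta$, gives $\E D^{q+1}\le C_q\bigl((H/S)^{q+1}+H\int x^{q+1}dM\bigr)$. So (iii) follows from \eqref{eq:mom}.

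Given the number $N$ of particles in $(0,x)$, the spacings between them are proportional to i.i.d.\ exponential variables. After adding $2$ to all velocities and exchanging space and time, \eqref{eq:BM} applies. It gives $F_t(x)\le\E(N+1)^{-1/2}\le x^{-1/2}$. By (i) and Markov's inequality, $H/2\le\int_0^{2H/S}F_t\le2\sqrt{2H/S}$, so $H\le32/S$. By \eqref{eq:mom} and the law of large numbers, the blocks of the process on $\R$ occur with intensity $S\cdot M$ per unit length. Hence $\rho\ge S/H$, which proves (iv).
\end{proof}

Each slow survivor tends to have a live block to itself. The next lemma makes this quantitative.

\begin{lemma}\label{lem:H}
For $v>0$, let $M_+=\mu((0,v])\,a_v/a_0$ and $M_-=\mu([-v,0))\,b_{-v}/b_0$. Then
\[
1/H\ge\max(M_+,M_-)\qquad\text{and}\qquad1/H\ge M_++M_--\tfrac12m(v)^2U_t(vt).
\]
\end{lemma}

\begin{proof}
We count blocks of the process on $\R$. Say that a block has type $+$ if a particle with velocity in $(0,v]$ starts at its left endpoint and is alive at time $t$. Define type $-$ by reflection. A particle at $y$ with velocity $w\in(0,v]$ begins a block of type $+$ if the process on its left avoids $\ell(y,0)$ and the process on its right avoids $\ell(y,w)$. So type $+$ has intensity at least $SM_+$. Similarly, type $-$ has intensity at least $SM_-$.

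Suppose that $[0,x]$ is a block of both types. The two outer processes avoid $\ell(0,0)$ and $\ell(x,0)$, and so does the $(0,x)$-process. The two end particles stay above $[0,vt]$ and $[x-vt,x]$, so the $(0,x)$-process has no cut in $(vt,x-vt)$. By the Mecke formula, such blocks have intensity at most
\[
\tfrac14m(v)^2\,S\;\E^\circ\bigl|\{x\in\mathcal Z:\mathcal Z\cap(vt,x-vt)=\varnothing\}\bigr|.
\]
The last set lies in $[0,vt]\cup[d,d+vt]$, where $d=\inf(\mathcal Z\cap(vt,\infty))$. Its expected measure is at most $2U_t(vt)$ by the strong Markov property. Live blocks have intensity $S/H$, so inclusion--exclusion finishes the proof.
\end{proof}

\section{Survival of slow particles}\label{sec:slow}

From now on $\mu$ is $k$-singular with $k\le1/50$. Write $\la z\ra=\max(1,|z|)$. By \eqref{eq:sing}, the function $m$ is locally Lipschitz on $(0,\infty)$, and
\begin{equation}\label{eq:m}
m'(y)\le\frac{k\,m(y)}y,\qquad\int\la u/y\ra^{-1/4}\mu(du)\le2m(y).
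\end{equation}

We define the cutoff speed $r(t)$ in terms of the process itself. Let $\bar S(t)=\frac1t\int_0^tS(s)\,ds$, and define $r$, $p$ and $L$ by
\[
p(t)=m(r(t)),\qquad L(t)=t\,r(t),\qquad p(t)L(t)\bar S(t)=1.
\]
Equivalently, $r\,m(r)=1/\int_0^tS$. Thus $r$ is continuous and strictly decreasing with $r(0+)=\infty$, and $p$ is non-increasing. It follows that $L$ is non-decreasing with $L(0+)=1$. Hence, for $s\le t$,
\begin{equation}\label{eq:p}
r(s)/r(t)\le t/s,\qquad p(s)/p(t)\le(t/s)^k.
\end{equation}

Let $R\ge6$ be a constant to be chosen, and assume that $R^k\le2$. Call a time $t_*$ \emph{good} if for all $0<s\le t\le t_*$,
\begin{gather}
S(s)/S(t)\le2\bigl(p(s)/p(t)\bigr)^2,\label{eq:H1}\\
a_{-v}(t)\le2a_v(t)\quad\text{and}\quad b_v(t)\le2b_{-v}(t)\qquad\text{for }v=r(t)/R.\label{eq:H2}
\end{gather}
These conditions are unchanged when $\mu$ is reflected. This section is devoted to the following statement.

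\begin{prop}\label{prop:good}
There are absolute constants $R$ and $k_0$ such that every time is good when $k\le k_0$. Moreover, with $\delta=Ck\log(1/k)$,
\begin{equation}\label{eq:sharp}
S(s)/S(t)\le e^{Ck}\bigl(p(s)/p(t)\bigr)^{1+\delta}\qquad\text{for }s\le t.
\end{equation}
\end{prop}

Until its proof is complete, all times are at most a good time $t_*$. It is important that the constants below depend on neither $t_*$ nor $R$.

\subsection{Estimates up to a good time}

By \eqref{eq:p} and \eqref{eq:H1},
\begin{equation}\label{eq:slowdecay}
a_0(s)/a_0(t)\le S(s)/S(t)\le2(t/s)^{2k}.
\end{equation}
Averaging over $s$ gives $S\le\bar S\le3S$, so $\frac13\le pLS\le1$. Another use of \eqref{eq:H1} then yields
\begin{equation}\label{eq:L}
c\Bigl(\frac{S(s)}{S(t)}\Bigr)^{3/2}\le\frac{L(t)}{L(s)}\le6\Bigl(\frac{p(s)}{p(t)}\Bigr)^3,\qquad\frac{r(s)}{r(t)}\ge\frac16\Bigl(\frac ts\Bigr)^{1/2}.
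\end{equation}

\begin{lemma}\label{lem:basic}
We have $H\le8/p$ and $\E D\le24L$. For all $x>0$ and $u\in\R$,
\[
\int_x^\infty F_t\le\frac{CL}{px},\qquad a_u(t)\le16\la u/r\ra^{2k}a_0(t).
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:H} with $v=r/R$, together with \eqref{eq:H2}, gives $1/H\ge m(v)/4\ge p/8$. The next two bounds follow from Lemma \ref{lem:live}(i) and Markov's inequality. The last one follows from \eqref{eq:H2} if $|u|\le r(t)/R$. Otherwise choose $s<t$ with $r(s)=R|u|$. Then
\[
a_u(t)\le a_u(s)\le2a_0(s)\le4\bigl(p(s)/p(t)\bigr)^2a_0(t)\le4\bigl(R|u|/r(t)\bigr)^{2k}a_0(t).\qedhere
\]
\end{proof}

Let $X$ be the starting point of the first particle of the $(0,\infty)$-process to reach the origin, and let $T$ be its arrival time. We show that $X$ is rarely much larger than $L$. Only $q=9/10$ is needed in this section, and for that value Lemma \ref{lem:basic} supplies the hypothesis.

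\begin{lemma}\label{lem:X}
Let $q\ge9/10$ and $K\ge1$. If $\E D_s^{q+1/10}\le KL(s)^{q+1/10}$ for all $s\le t$, then
\[
\E[X^q;T\le t]\le CK\,L(t)^q\,a_0(t).
\]
\end{lemma}

\begin{proof}
By the decomposition \eqref{eq:first}, the left side is $\int_{u<0}J(u)\,\mu(du)$, where
\[
J(u)=\int_0^{|u|t}x^q\,\Delta^{0,u}(x)\,a_u(T)\,dx,\qquad T=x/|u|.
\]
Fix $u$, and define $s\le t$ by $r(s)=\max(|u|,r(t))$.

First consider $2^{-j-1}s<T\le2^{-j}s$ with $j\ge0$. Here $x\le2^{-j}L(s)$. Lemma \ref{lem:basic} and \eqref{eq:slowdecay} give $a_u(T)\le C2^{2kj}a_0(s)$. By \eqref{eq:tri}, the integral of $\Delta^{0,u}$ is at most $H(s)\le8/p(s)$. Summing over $j$, the times $T\le s$ contribute at most $CL(s)^qa_0(s)/p(s)$.

Next consider $2^js<T\le s'$, where $j\ge0$ and $s'=\min(2^{j+1}s,t)$. This occurs only if $|u|=r(s)$. So $x>2^jL(s)$ and $a_u(T)\le a_u(s)\le16a_0(s)$. By \eqref{eq:tri}, Lemma \ref{lem:live}(i) and the hypothesis, the integral of $x^q\Delta^{0,u}$ over this range is at most
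\[
(2^jL(s))^{-1/10}\,\frac{8KL(s')^{q+1/10}}{p(s')}\le CK\,2^{(4k-1/10)j}\,\frac{L(t)^{q-9/10}L(s)^{9/10}}{p(s)}.
\]
We used $L(s')\le L(t)$ and the bound $L(s')/p(s')\le C2^{4kj}L(s)/p(s)$, which follows from \eqref{eq:p} and \eqref{eq:L}. Summing over $j$ and adding the first range,
\[
J(u)\le CK\,L(t)^q\Bigl(\frac{L(s)}{L(t)}\Bigr)^{9/10}\frac{a_0(s)}{p(s)}.
\]

Put $\eta=p(s)/p(t)\ge1$. Since $\frac13\le pLS\le1$, we have $L(s)a_0(s)\le3L(t)a_0(t)/\eta$. Also $L(t)/L(s)\le6\eta^3$. Therefore $J(u)\le CKL(t)^qa_0(t)\,\eta^{-1/2}/p(s)$. Finally, $p(s)=\max(m(|u|),p(t))$, and $m(|u|)$ is uniform on $[0,1]$ under $\mu$. Hence $\int\eta^{-1/2}p(s)^{-1}\mu(du)\le3$.
\end{proof}

Through the factorization, this bound on long distances gives a bound on short ones.

\begin{lemma}\label{lem:short}
If $|u|\le r(t)/R$ and $x\le L(t)$, then
\[
U_t^u(x)\le\frac C{p(t)}\Bigl(\frac x{L(t)}\Bigr)^{1/3}.
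\]
\end{lemma}

\begin{proof}
Letting $s\to0$ in \eqref{eq:L} gives $L(t)\le6/p(t)^3$. For $x\le1$ the claim therefore follows from $U_t^u(x)\le x$. For $x>1$, choose $s\le t$ with $L(s)=x$, and put $\lambda=1/x$. Since $a_w(\cdot,\lambda)\ge a_w(\cdot)$ for every $w$, equation \eqref{eq:first} and Lemma \ref{lem:X} give
\[
a_0(s,\lambda)-a_0(s)\le\E[1-e^{-\lambda X};T\le s]\le\lambda^{9/10}\,\E[X^{9/10};T\le s]\le Ca_0(s).
\]
By \eqref{eq:ratio} and \eqref{eq:H2}, we have $a_u(s,\lambda)\le2a_0(s,\lambda)\le Ca_0(s)$. The same holds for $b$. Now \eqref{eq:WH} yields
\[
U_t^u(x)\le U_s^u(x)\le e\,\hat G_s^u(\lambda)\le CL(s)S(s)\le C/p(s).
\]
By \eqref{eq:L}, $p(s)\ge p(t)\,(L(t)/6x)^{1/3}$.
\end{proof}

\subsection{Improving the estimates}

We first improve \eqref{eq:H2}. If one of two nearby lines is hit and the other is not, then some trajectory ends in the thin wedge between them.

\begin{lemma}\label{lem:wedge}
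If $0<v\le r(t)/R$, then $a_{-v}(t)-a_v(t)\le C(v/r(t))^{1/6}a_0(t)$.
\end{lemma}

\begin{proof}
The difference is the probability that the $(0,\infty)$-process touches $\ell(0,v)$ but avoids $\ell(0,-v)$. Suppose that the first particle to touch $\ell(0,v)$ starts at $x$ with velocity $u<v$. The particles to its left annihilate inside the triangle. So it lives until the first time $\tau$ at which the $(x,\infty)$-process touches $\ell(x,u)$, where we set $\tau=t$ if this does not happen. We must have $-v\tau<x+u\tau\le v\tau$. The law of $\tau$ does not depend on $x$, and $\P[\tau>s]=a_u(s)$ for $s<t$. Hence
\[
a_{-v}(t)-a_v(t)\le\int_{u<v}\mu(du)\;\E\int_0^\infty\mathbf 1_{\{|x+u\tau|\le v\tau\}}\,\Delta^{v,u}(x)\,dx.
\]

Let $s=2^{-j}t$ with $j\ge0$, and suppose that $\tau\in(s/2,s]$. In the inner integral, $x$ ranges over an interval of length at most $2vs\le L(s)$. By \eqref{eq:tri}, the integrand is at most $F_s^{u'}(x)$, where $u'=\max(u,0)\le v$. So \eqref{eq:subadd} and Lemma \ref{lem:short} bound the inner integral by $C(v/r(s))^{1/3}/p(s)$. If $|u|>r(s)$, then $u'=0$ and $x\ge|u|s/4$, so Lemma \ref{lem:basic} also bounds it by $Cr(s)/(|u|p(s))$. Taking the geometric mean in this case, the inner integral is always at most
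\[
\frac C{p(s)}\Bigl(\frac v{r(s)}\Bigr)^{1/6}\la u/r(s)\ra^{-1/2}.
\]
By Lemma \ref{lem:basic} and \eqref{eq:slowdecay}, $\P[\tau>s/2]\le C\la u/r(s)\ra^{2k}2^{2kj}a_0(t)$. We integrate over $u$ using \eqref{eq:m}, and bound $r(s)$ from below using \eqref{eq:L}. This gives
\[
a_{-v}(t)-a_v(t)\le C\Bigl(\frac v{r(t)}\Bigr)^{1/6}a_0(t)\sum_{j\ge0}2^{(2k-1/12)j}.\qedhere
\]
\end{proof}

Now fix $R\ge6$ so large that $CR^{-1/6}\le1/4$ in Lemma \ref{lem:wedge}. Put $N=k^{-6}$ and $\epsilon=k\log(1/k)$, and take $k$ small enough that $N\ge R$ and $R^k\le2$. Note that $N^k=1+O(\epsilon)$. Apply Lemma \ref{lem:H} with $v=r/N$, and estimate its terms by Lemmas \ref{lem:short} and \ref{lem:wedge}. We obtain $1/H\ge N^{-k}p(1-Ck)-Ck^2p$. So, for small $k$,
\begin{equation}\label{eq:Hsharp}
H\le(1+C\epsilon)/p.
\end{equation}
This allows us to improve \eqref{eq:H1}.

\begin{lemma}\label{lem:hazard}
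For $s\le t$,
\[
\log\frac{S(s)}{S(t)}\le(1+C\epsilon)\log\frac{p(s)}{p(t)}+Ck.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:first}, $\log(a_0(s)/a_0(t))=\int_{u<0}I(u)\,\mu(du)$, where
\[
I(u)=\int_{|u|s}^{|u|t}\Delta^{0,u}(x)\,\frac{a_u(T)}{a_0(T)}\,dx,\qquad T=x/|u|.
\]
The mirror formula for $b_0$ defines $I(u)$ for $u>0$, so that $\log(S(s)/S(t))=\int I\,d\mu$. It suffices to estimate $I(u)$ for $u<0$. Fix $u$, and put $z(T)=|u|/r(T)$ and $m_u=m(|u|)$.

Consider the times $T\in(t'/2,t']$, where $t'\le t$, and write $z=z(t')$. On this range $\Delta^{0,u}\le F_{t'}$ and $zL(t')/2<x\le zL(t')$. Also $a_u(T)/a_0(T)\le16\la z\ra^{2k}$ and $m_u\le\la z\ra^kp(t')$. Use Lemma \ref{lem:short} if $z\le1$ and Lemma \ref{lem:basic} if $z>1$. We find that the range contributes at most $C\min(z,1/z)^{1/3}/m_u$. By \eqref{eq:L}, $z$ grows at least geometrically along dyadic times. Summing, for any $\gamma\in(0,1]$,
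\begin{equation}\label{eq:outside}
\text{the times with }z(T)\le\gamma\text{ or }z(T)\ge1/\gamma\text{ contribute at most }C\gamma^{1/3}/m_u.
\end{equation}

If $|u|<r(t)$, then \eqref{eq:outside} applies to all of $I(u)$ with $\gamma=|u|/r(t)$. If $|u|>r(s)$, it applies with $\gamma=r(s)/|u|$. By \eqref{eq:m}, these velocities contribute at most $Ck$ to $\int I\,d\mu$. For the remaining ones, note that
\begin{equation}\label{eq:logp}
\int_{r(t)\le|u|\le r(s)}\frac{\mu(du)}{m_u}=\log\frac{p(s)}{p(t)}.
\end{equation}
Taking $\gamma=1$ in \eqref{eq:outside} gives the preliminary bound
\begin{equation}\label{eq:crude}
\log\frac{S(s)}{S(t)}\le C\log\frac{p(s)}{p(t)}+Ck\qquad\text{for all }s\le t\le t_*.
\end{equation}

To sharpen it, let $r(t)\le|u|\le r(s)$. Define $t_1\le t$ by $z(t_1)=1/N$, and let $t_2$ be the last time in $[t_1,t]$ with $z\le N$. By \eqref{eq:outside}, the times outside $[t_1,t_2]$ contribute at most $Ck^2/m_u$. Since $p(t_1)/p(t_2)\le N^{2k}$, Lemma \ref{lem:wedge} and \eqref{eq:crude} show that for $T\in[t_1,t_2]$,
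\[
\frac{a_u(T)}{a_0(T)}\le\frac{a_u(t_1)}{a_0(t_1)}\cdot\frac{S(t_1)}{S(t_2)}\le1+C\epsilon.
\]
By \eqref{eq:tri} and \eqref{eq:Hsharp}, the integral of $\Delta^{0,u}$ over these times is at most $H(t_2)\le(1+C\epsilon)N^k/m_u$. Hence $I(u)\le(1+C\epsilon)/m_u$, and \eqref{eq:logp} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
For small $t$ we have $p(t)=1$, while $S(t)$ and $L(t)$ are close to $1$. With $v=r(t)/R$, both $a_v(t)$ and $b_{-v}(t)$ are at least $e^{-L(t)/R-t}>1/2$. So small times are good. By continuity, a limit of good times is good.

Suppose that $t_*$ is good and $k$ is small. By Lemma \ref{lem:wedge} and the choice of $R$, condition \eqref{eq:H2} holds up to $t_*$ with the factor $5/3$ in place of $2$. By Lemma \ref{lem:hazard}, condition \eqref{eq:H1} holds with the factor $3/2$. The function $S/p^2$ extends continuously to $[0,\infty)$, and $a_v(t)$ and $b_v(t)$ are jointly continuous. So some later time is good. Thus every time is good, and \eqref{eq:sharp} is Lemma \ref{lem:hazard}.
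\end{proof}

\section{Fast particles do not survive}\label{sec:fast}

Assume now that $k\le k_0$, so that the estimates of Section \ref{sec:slow} hold at all times. By Lemma \ref{lem:live}(ii), a fast particle can survive only when the next live block ends far away. We show that this is unlikely.

\begin{lemma}\label{lem:moments}
For all $q\ge1$ and $t>0$, we have $\E\xi_t^q+\E D_t^q\le C_qL(t)^q$.
\end{lemma}

\begin{proof}
For $u<0$ and $x>0$, write $T=x/|u|$, and let
\[
\Lambda(du,dx)=\Delta^{0,u}(x)\,\frac{a_u(T)}{a_0(T)}\,\mu(du)\,dx.
\]
Then $a_0(T)\,d\Lambda$ is the law of the first particle to reach the origin, and the $T$-marginal of $\Lambda$ is $-d\log a_0$. Take the logarithmic derivative of \eqref{eq:first} in $t$ and apply \eqref{eq:ratio}. This gives
\[
\E e^{-\lambda\xi_t}=\frac{a_0(t)}{a_0(t,\lambda)}=\exp\Bigl(-\int_{T\le t}\bigl(1-\E e^{-\lambda(x+Y_T^{u,0})}\bigr)\,d\Lambda\Bigr).
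\]
So $\xi_t$ can be realized as the sum of independent marks $x+Y_T^{u,0}$ over the points with $T\le t$ of a Poisson process with intensity $\Lambda$. Let $\phi_q(t)=\E\xi_t^q$, which is finite. Adding the marks in order of $T$ and using \eqref{eq:dom},
\begin{equation}\label{eq:phi}
\phi_q(t)\le\int_{T\le t}\bigl(\E(\xi_T+\xi_T'+x)^q-\phi_q(T)\bigr)\,d\Lambda,
\end{equation}
where $\xi_T'$ is an independent copy of $\xi_T$.

We prove by induction on $q=\frac9{10},\frac{14}{10},\frac{19}{10},\dots$ that $\phi_q\le C_qL^q$, together with its mirror statement. By Lemma \ref{lem:live}(iii), each case also gives $\E D^{q+1}\le C_qL^{q+1}$. So the hypothesis of Lemma \ref{lem:X} is available at every step. We claim that the integrand in \eqref{eq:phi} is at most
\[
\phi_q(T)+C_q\bigl(x^q+L(T)^q\bigr).
\]
For $q=9/10$ this follows from subadditivity. For larger $q$, use the induction hypothesis and the inequality
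\[
(y_1+y_2+y_3)^q\le\sum_iy_i^q+C_q\sum_{i\ne j}y_i^{q-1/2}y_j^{1/2}\qquad(y_i\ge0).
\]
Gronwall's inequality, with integrating factor $a_0$, now gives
\[
\phi_q(t)\le C_q\int_{T\le t}\frac{a_0(T)}{a_0(t)}\bigl(x^q+L(T)^q\bigr)\,d\Lambda=\frac{C_q}{a_0(t)}\,\E\bigl[X^q+L(T)^q;T\le t\bigr].
\]
Lemma \ref{lem:X} bounds the term with $X$. For the other term, \eqref{eq:L} gives $L(T)\le CL(t)(a_0(t)/a_0(T))^{3/2}$. Since $3q/2>1$,
\[
\E[L(T)^q;T\le t]\le C_qL(t)^q\int_{a_0(t)}^1\Bigl(\frac{a_0(t)}y\Bigr)^{3q/2}dy\le C_qL(t)^qa_0(t).
\]
This completes the induction. Jensen's inequality covers the remaining values of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For $v>0$, Lemmas \ref{lem:live}(ii) and \ref{lem:moments} give $a_v\le C_n\la v/r\ra^{-n-1}a_0$, and Lemma \ref{lem:basic} gives $b_v\le16\la v/r\ra^{2k}b_0$. The case $v<0$ is the mirror image. Combining this with \eqref{eq:H2},
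\begin{equation}\label{eq:profile}
\tfrac14S(t)\,\mathbf 1_{\{|v|\le r/R\}}\le a_v(t)b_v(t)\le C_n\,S(t)\la v/r\ra^{-n}.
\end{equation}
Integrating and using \eqref{eq:rho} and \eqref{eq:m}, we obtain $c\,pS\le\rho\le C\,pS$. Thus $\rho$ is comparable to $1/L$. It follows that $r$ is comparable to $\sigma$, and $p$ to $m(\sigma)$. Part (ii) is now a restatement of \eqref{eq:profile}.

Letting $s\to0$ in \eqref{eq:sharp} gives $S\ge c\,p^{1+\delta}$. Lemma \ref{lem:live}(iv) gives $S^2\le32\rho\le CpS$. Therefore
\begin{equation}\label{eq:Sp}
c\,p^{1+\delta}\le S\le Cp,
\end{equation}
and multiplying by $p$ proves part (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $m(r)=\min(r^k,1)$. Since $r(1)=L(1)\ge1$, we have $p(1)=1$, and so $r(1)\le6$ by \eqref{eq:L}. Thus, for $t\ge1$, we have $r/R\le1$ and $p\le r^k\le2p$. Integrating $v^2$ against \eqref{eq:profile} with $n=4$ shows that $\rho\,\vr^2$ is comparable to $k\,r^{2+k}S$. Hence $\vr$ is comparable to $\sqrt k\,r$, which proves (i).

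For (ii), we have $\rho\le Cp^2\le C(t\rho)^{-2k}$. So $\rho\le Ct^{-2k/(1+2k)}\le Ct^{-2k+4k^2}$. In the other direction, $L\ge1$ gives $p\ge t^{-k}$, so $\rho\ge c\,p^{2+\delta}\ge c\,t^{-(2+\delta)k}$.
\end{proof}

\section{Applications to the bullet process}\label{sec:bullet}

By gluing, $\theta(v)=\lim_{t\to\infty}a_v(t)$. A particle with negative velocity is in danger from the right only until the cutoff falls below its speed. After that, the particles that could catch it are themselves dying out.

\begin{proof}[Proof of Theorem \ref{thm:theta}]
By \eqref{eq:L}, $r(t)\to0$. For $v>0$, Lemmas \ref{lem:live}(ii) and \ref{lem:basic} give $a_v(t)\le24r(t)/v$, so $\theta(v)=0$.

Now let $v<0$, and define $t_v$ by $r(t_v)=|v|$. Fix $s=2^jt_v$ with $j\ge1$, and write $r$, $p$ and $L$ for the values at time $s$. By \eqref{eq:first} and \eqref{eq:tri},
\[
\log\frac{a_v(s/2)}{a_v(s)}\le\int_{u<v}\mu(du)\,\frac{a_u(s/2)}{a_v(s)}\int_{(v-u)s/2}^\infty F_s^{v,0}(x)\,dx.
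\]
Lemma \ref{lem:factor}, together with \eqref{eq:dom} and Lemmas \ref{lem:live}(i) and \ref{lem:moments}, gives
\[
\int_y^\infty F_s^{v,0}\le\frac{a_v(s)}{a_0(s)}\,H(s)\,\P[\xi_s+D_s>y]\le\frac{a_v(s)}{a_0(s)}\cdot\frac Cp\,\la y/L\ra^{-2},
\]
where $\xi_s$ and $D_s$ are independent. For $u<v$, Lemma \ref{lem:basic} and \eqref{eq:slowdecay} give $a_u(s/2)\le C(|u|/r)^{2k}a_0(s)$. By \eqref{eq:sing} and \eqref{eq:m}, the measure $\mu$ has density at most $kp\,(|u|/r)^{k-1}/r$ there. Hence
\[
\log\frac{a_v(s/2)}{a_v(s)}\le Ck\int_{u<v}\Bigl(\frac{|u|}r\Bigr)^{3k-1}\Bigl\la\frac{v-u}r\Bigr\ra^{-2}\frac{du}r\le Ck\Bigl(\frac r{|v|}\Bigr)^{1-3k}.
\]
Since $r/|v|\le6\cdot2^{-j/2}$, these bounds sum over $j$ to at most $Ck$. With Lemma \ref{lem:basic}, we conclude that
\[
e^{-Ck}a_0(t_v)\le e^{-Ck}a_v(t_v)\le\theta(v)\le a_v(t_v)\le16a_0(t_v).
\]
This proves (i). If $\mu$ is symmetric, then $a_0=\sqrt S$. Since $p(t_v)=m(|v|)$, part (ii) follows from \eqref{eq:Sp}.
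\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bullet}]
As in \cite{DKJ,ST}, exchanging space and time turns a bullet fired at time $x$ with speed $w$ into a particle started at $x$ with velocity $1/w$. Subtracting a constant from all velocities does not change which pairs collide. So we may give the particle velocity $v=1/w-1/w_0\in[-\frac12,\frac12]$.

The law of $v$ is supported on an interval containing $0$. Its density there is proportional to $|v|^{k-1}(ww_0)^{k-1}w^2$, and $(ww_0)^{k-1}w^2\in[\frac14,4]$. It follows that $y\,m'(y)\le16k\,m(y)$ for almost every $y$, so this law is $16k$-singular. A first bullet with speed $w$ survives with probability $\theta(1/w-1/w_0)$, and Theorem \ref{thm:theta}(i) gives the first claim.

Any bullet that survives must also survive when the earlier bullets are deleted. If $w_0=2$, then almost surely every bullet is slower than $w_0$, so each one survives with probability zero.
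\end{proof}

\end{document}
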